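\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathcal E}\def\eps{\varepsilon}
\def\A{\mathscr A}\def\Re{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The reachable space of the heat equation in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the reachable space of the boundary controlled heat equation in any dimension and in domains of general shape. In every smooth bounded domain, the space of states reachable with $L^2$ Dirichlet controls is exactly a continuous sum, over the boundary, of translates of one explicit Hilbert space of holomorphic functions. Outside a convex obstacle with positive curvature, a function is reachable if and only if it has Gaussian decay and an explicit series of weighted norms of its derivatives converges; the control is then given by a formula. Near an arbitrary compact set, and for arbitrary entire lower order terms, the reachable states are exactly the finite sums of functions holomorphic in sets $\{|\operatorname{Im} z|<\dist(\Re z,K)\}$, with $K$ convex and disjoint from that set. The Stokes system is covered as well.
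\end{abstract}

\noindent\textbf{Keywords:} Control theory, Heat equation, Reachable space, Holomorphic functions.

\noindent\textbf{MSC 2020:} 93B03, 35K05, 93C20, 32A37.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article determines which states the heat equation can reach when it is controlled from the boundary of a domain of $\R^d$, $d\ge2$. A nearly sharp answer is known for the ball \cite{SW,ETS}. Both of these papers leave other geometries as an open problem.

\subsection{Main results}

Fix $d\ge2$ and $T>0$. Let $\Omega$ be a domain with smooth compact boundary and outward normal $\nu$. We consider
\begin{equation}\label{heat}
\left\{\begin{array}{ll}
\partial_ty-\Delta y=0&\text{in }(0,T)\times\Omega,\\
y=u&\text{on }(0,T)\times\partial\Omega,\\
y(0)=0&\text{in }\Omega,
\end{array}\right.
\end{equation}
with $u\in L^2((0,T)\times\partial\Omega)$. The solution, defined by transposition, lies in $L^2((0,T)\times\Omega)$ and is smooth in $[0,T]\times\Omega$. The reachable space $\mathscr R_T(\Omega)$ is the set of the states $y(T)$, normed by the least norm of a control. If $\Omega$ is bounded, the equation is null-controllable in any time \cite{FI}. The space then depends neither on $T$ nor on the initial datum in $L^2(\Omega)$ \cite{Se}, and we write $\mathscr R(\Omega)$.

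For an open set $U\subset\R^d$ we set, as in \cite{SW},
$$\E(U):=\{a+ib\in\C^d:\ a\in U,\ |b|<\dist(a,\partial U)\}.$$
Let $K$ be a compact convex set, $K^c=\R^d\setminus K$ and $\delta=\dist(\cdot,K)$. For $\gamma\ge1$, we denote by $\A^\gamma(K)$ the Hilbert space of the $f\in C^\infty(K^c)$ such that
\begin{equation}\label{norm}
\|f\|_{\A^\gamma}^2:=\sum_{k=0}^\infty\frac{2^k}{\Gamma(2k+\gamma+1)}\int_{K^c}|\nabla^kf|^2\,\frac{\delta^{2k+\gamma}}{(1+\delta)^{(d-1)/2}}\,dx<\infty,
\end{equation}
where $|\nabla^kf|^2=\sum_{i_1,\dots,i_k}|\partial_{i_1}\cdots\partial_{i_k}f|^2$. Its elements extend holomorphically to $\E(K^c)$ (Lemma \ref{L-ext}).

\paragraph{Reachable space in a bounded domain.}

\begin{theorem}\label{T-bdd}
Let $\Omega$ be a smooth bounded domain. Let $r>0$ be so small that $(p,s)\mapsto p+s\nu(p)$ is an embedding of $\partial\Omega\times[-2r,2r]$, and set $\A:=\A^{(d+1)/2}(\overline B(0,r))$. Then
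\begin{equation}\label{sum}
\mathscr R(\Omega)=\Big\{x\mapsto\int_{\partial\Omega}f_p\big(x-p-r\nu(p)\big)\,d\sigma(p)\ :\ (f_p)_p\in L^2(\partial\Omega;\A)\Big\}.
\end{equation}
The least norm of a control is equivalent to the least norm of $(f_p)_p$.
\end{theorem}

The space $\A$ depends only on $d$ and $r$. The domain enters only through the centres of its exterior tangent balls, and it need be neither convex nor analytic.

\paragraph{Reachable space outside a convex obstacle.} Here no sum is needed, and reachability is tested directly on the target.

\begin{theorem}\label{T-ext}
Let $K$ be a compact convex set with smooth boundary and positive principal curvatures. A function $f$ belongs to $\mathscr R_T(K^c)$ if and only if $f\in\A^1(K)$ and
\begin{equation}\label{decay}
\limsup_{x\in\R^d,\ |x|\to\infty}\frac{\log|f(x)|}{|x|^2}\le-\frac1{4T}.
\end{equation}
The control is then unique and satisfies $C^{-1}\|f\|_{\A^1}\le\|u\|_{L^2}\le C\|f\|_{\A^1}$, with $C=C(K,T)$. It is the boundary value of $Y_f(T-t,\cdot)$, where $Y_f$ is the explicit integral \eqref{Y}.
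\end{theorem}

This also settles a bounded problem in which the control acts on an arbitrarily small part of the boundary.

\begin{corollary}\label{C-box}
Let $K\subset Q=(0,1)^d$ be as in Theorem \ref{T-ext}, and let $\mathcal G$ be the group generated by the reflections in the faces of $Q$. Consider the heat equation in $Q\setminus K$, starting from $0$, with $y=0$ on $\partial Q$ and an $L^2$ Dirichlet control on $\partial K$. Its reachable states are exactly the functions $\sum_{g\in\mathcal G}(\det g)\,f\circ g$, where $f\in\A^1(K)$ satisfies \eqref{decay}.
\end{corollary}

\paragraph{Reachable space in the presence of lower order terms.} Let
$$P=\partial_t-\Delta+q+W\cdot\nabla,$$
where $q(t,z)$ and $W(t,z)$ are measurable in $t$, entire in $z\in\C^d$, and bounded on the bounded subsets of $(0,T)\times\C^d$. A \emph{solution from rest} in an open set $U$ is a function $y\in C([0,T];L^2_{loc}(U))\cap L^2(0,T;H^1_{loc}(U))$ with $Py=0$ and $y(0)=0$. For a compact set $L\subset\R^d$, let $\mathscr R_P^+(L)$ be the space of the germs along $L$ of the states $y(T)$, where $y$ is a solution from rest in a neighbourhood of $L$.

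\begin{theorem}\label{T-lot}
A germ belongs to $\mathscr R^+_P(L)$ if and only if it is a finite sum
\begin{equation}\label{finite}
f_1+\dots+f_n,\qquad f_j\in\Hol(\E(K_j^c)),
\end{equation}
where the $K_j$ are compact convex sets disjoint from $L$. The $K_j$ can be taken to be balls. In particular, $\mathscr R_P^+(L)$ does not depend on $q$, $W$ or $T$.
\end{theorem}

Thus, in any bounded domain $\Omega$, every sum \eqref{finite} with $K_j\cap\overline\Omega=\emptyset$ is reachable with a continuous boundary control. Conversely, every reachable state has the form \eqref{finite} near each compact subset of $\Omega$. No growth condition is involved. For instance, let the convex hull of $p_1,\dots,p_n$ miss $\overline\Omega$, and let $\Phi$ be holomorphic in $\C^d\times\{\Re\zeta>0\}^n$. Then $\Phi(x,|x-p_1|^2,\dots,|x-p_n|^2)$ is reachable, however close to $\partial\Omega$ the points are.

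\begin{corollary}\label{C-Stokes}
A germ of vector field along $L$ is the state at time $T$ of a smooth solution of
$$\partial_tv-\Delta v+\nabla\pi=0,\qquad\dv v=0,\qquad v(0)=0,$$
in a neighbourhood of $L$ if and only if it is divergence free and its components have the form \eqref{finite}.
\end{corollary}

\subsection{Related references and comparison with earlier results}

\paragraph{In dimension $d=1$.} On the half-line, Aikawa, Hayashi and Saitoh \cite{AHS} identified the range of the input map with a Bergman space on the sector $\E((0,\infty))$. They also proved that the square of the Bergman norm equals
$$\sum_k\frac{2^k}{(2k+1)!}\int_0^\infty|f^{(k)}|^2x^{2k+1}\,dx.$$
This series is the model for \eqref{norm}. A new proof of the identity is given in \cite{HO26}.

On an interval, the problem goes back to \cite{FR}, and the role of the square $\E(\Omega)$ emerged in \cite{MRR,DE,HKT}. The first exact descriptions are due to Orsoni \cite{Or} and to Kellay, Normand and Tucsnak \cite{KNT}. They express $\mathscr R(\Omega)$ as a sum of two Bergman spaces, one for each boundary point. Hartmann and Orsoni \cite{HO21} then showed that this sum is the Bergman space of the square. Lower order terms are studied in \cite{LR,ELT}.

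\paragraph{In dimension $d\ge2$.} A subspace of the reachable space, defined through the Dirichlet eigenfunctions, is given in \cite{FZ}. Strohmaier and Waters \cite{SW} proved that reachable states are holomorphic in $\E(\Omega)$. When $\Omega$ is a ball, they proved that all functions holomorphic near $\overline{\E(\Omega)}$ are reachable. Ervedoza and Tendani-Soler \cite{ETS} extended the result for the ball to holomorphic lower order terms and to semilinear equations. They ask about other domains, other control sets and the Stokes system. We know of no exact description in the literature for $d\ge2$.

\medskip
Our results compare with these works as follows.
\begin{itemize}
\item Theorem \ref{T-bdd} extends the exact description of \cite{Or,KNT} from the interval to all smooth bounded domains.
\item Theorem \ref{T-ext} extends that of \cite{AHS} from the half-line to the exterior of a convex body.
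\item Theorem \ref{T-lot} gives, in every domain, a description as precise as that of \cite{SW,ETS} in the ball.
\end{itemize}

Some limits should be stated. As in \cite{Or,KNT}, the criterion in a bounded domain is the existence of a decomposition, and we do not reduce it to a single function space. With lower order terms, we assume entire coefficients and we do not obtain the exact $L^2$ space. Controls on an arbitrary open part of the boundary are not treated.

\subsection{Ideas and strategy of the proofs}

Outside a convex set, the heat equation can be solved backward in time. One integrates the heat kernel over a complex contour that escapes to infinity along a null cone. This is a form of the Wick rotation of \cite{SW}, which is also used, together with deformations of contours, in \cite{ETS}. We then show that the series \eqref{norm} is an energy for the heat flow: up to bounded terms, its time derivative is the squared $L^2$ norm of the boundary value. The factor $(1+\delta)^{-(d-1)/2}$ comes from the transport equation of geometric optics. These two facts give Theorem \ref{T-ext} in Section \ref{S-ext}.

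Section \ref{S-bdd} proves Theorem \ref{T-bdd}. An exterior tangent ball is within distance $s$ of $\partial\Omega$ over a cap of area about $s^{(d-1)/2}$. This shifts the index $\gamma$ from $1$ to $(d+1)/2$. The argument uses area integral estimates in the spirit of \cite{Br2}.

Section \ref{S-lot} proves Theorem \ref{T-lot}. We apply the theorem of \cite{ETS} in very large balls that avoid $K$. By a Carleman estimate of \cite{ESS}, the resulting trajectories agree up to $e^{-M/(T-t)}$, with $M$ as large as we please. We glue them and remove the error by null-controllability. Only that section depends on \cite{ETS}.

\section{The heat equation outside a convex set}\label{S-ext}

In this section we solve the heat equation backward outside a non-empty compact convex set $K$, and we compare the final state with the boundary values.

We write $z^2=\sum z_j^2$, $G(t,z)=(4\pi t)^{-d/2}e^{-z^2/4t}$ and $h(\theta)=\max_{p\in K}\theta\cdot p$. In $K^c$ the function $\delta$ is $C^1$, and
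$$\delta(x)=\max_{|\theta|=1}\big(\theta\cdot x-h(\theta)\big),\qquad\delta(x+s\nabla\delta(x))=\delta(x)+s\quad(s\ge0).$$
The maximum is attained at $\theta=\nabla\delta(x)$. For $\eps\ge0$ we set $\Omega_\eps=\{\delta>\eps\}$ and $\E_\eps=\{a+ib:|b|<\delta(a)-\eps\}$, so that $\E_0=\E(K^c)$. Then
\begin{equation}\label{cover}
\E_\eps=\bigcup_{x\in\Omega_\eps}B_{\C^d}\Big(x,\frac{\delta(x)-\eps}{\sqrt2}\Big).
\end{equation}
Indeed, these balls lie in $\E_\eps$ because $\delta$ is $1$-Lipschitz. Conversely, $a+ib\in\E_\eps$ lies in the ball with centre $x=a+(\delta(a)-\eps)\nabla\delta(a)$.

Let $\mathscr H(K)$ be the space of the $f\in\Hol(\E_0)$ that have polynomial growth in $\E_\eps$ for each $\eps>0$. It is stable under differentiation. We call a solution $y\in C^\infty([0,T]\times K^c)$ of the heat equation \emph{tempered} if $y(t)\in\mathscr H(K)$ for all $t$, with bounds uniform in $t$.

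\subsection{Holomorphic extensions}

The first lemma follows the one-dimensional argument of \cite{HO26}.

\begin{lemma}\label{L-ext}
Let $\gamma\ge1$. Then $\A^\gamma(K)\subset\mathscr H(K)$, and $|f(z)|\le C_\eps(1+|z|)^m\|f\|_{\A^\gamma}$ in $\E_\eps$, with $m=m(d,\gamma)$.
\end{lemma}

\begin{proof}
Let $\delta=\delta(x)>\eps$. The Sobolev inequality in $B(x,\eps/2)$ gives
$$|\nabla^kf(x)|^2\le C_\eps\sum_{j=0}^d\int_{B(x,\eps/2)}|\nabla^{k+j}f|^2\le C_\eps\|f\|_{\A^\gamma}^2(1+\delta)^d\sum_{j=0}^d\frac{\Gamma(2k+2j+\gamma+1)}{2^k(\delta-\eps/2)^{2k}}.$$
By Stirling's formula, there is $n=n(d,\gamma)$ such that
$$\frac{|\nabla^kf(x)|}{k!}\le C_\eps\|f\|_{\A^\gamma}(1+\delta)^d(k+1)^n\Big(\frac{\sqrt2}{\delta-\eps/2}\Big)^k.$$
Hence $f$ is real analytic. Its Taylor series at $x$ converges in the ball of \eqref{cover} with centre $x$, and is bounded there by $C_\eps(1+\delta)^m\|f\|_{\A^\gamma}$. If two such balls meet, their intersection is convex and meets $\R^d$, so the two series agree on it. We conclude with \eqref{cover}.
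\end{proof}

\begin{lemma}\label{L-fwd}
Let $y\in C^\infty([0,T]\times K^c)$ solve the heat equation, with $y(0)=0$ and polynomial growth in each $[0,T]\times\Omega_\eps$. Then $y$ is tempered, $|y(t,z)|\le C_\eps e^{-c_\eps|z|}$ in $[0,T]\times\E_\eps$, and $y(T)$ satisfies \eqref{decay}.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, vanish near $K$ and equal $1$ in $\Omega_{\eps/2}$. The function $F=(\partial_t-\Delta)(\chi y)$ is bounded and supported in $\{\delta\le\eps/2\}$. By uniqueness for the Cauchy problem,
\begin{equation}\label{pot}
y(t,x)=\int_0^t\!\!\int G(t-s,x-p)F(s,p)\,dp\,ds\qquad(x\in\Omega_\eps).
\end{equation}
This gives \eqref{decay}. For $z=a+ib\in\E_\eps$ and $\delta(p)\le\eps/2$, we have
$$\Re(z-p)^2\ge(\delta(a)-\eps/2)^2-(\delta(a)-\eps)^2\ge\eps\delta(a)/4.$$
So \eqref{pot} extends holomorphically to $\E_\eps$, with the stated bound.
\end{proof}

\subsection{An explicit solution of the backward heat equation}

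For $|\theta|=1$, $\eta>0$ and $s\ge0$, consider the Lipschitz surface
$$\Lambda_s(\theta,\eta)=\{v=\psi\,\theta+i\xi:\ \xi\in\R^d\},\qquad\psi=\psi(\xi)=s+(|\xi|-\eta)_+,$$
oriented by $\xi$. On it, $dv:=dv_1\wedge\dots\wedge dv_d=i^d(1-i\theta\cdot\nabla\psi)\,d\xi$. Moreover
\begin{equation}\label{Rev}
\Re v^2\le-\min(|\xi|^2,\eta|\xi|)\qquad\text{on }\Lambda_0(\theta,\eta).
\end{equation}
We say that $(\theta,\eta)$ is \emph{admissible} at $z=a+ib\in\E_0$ if $\eta<\theta\cdot a-h(\theta)-|b|$. In that case $z+\Lambda_0(\theta,\eta)\subset\E_\eps$ for some $\eps>0$, because $\delta(a+\psi\theta)\ge\theta\cdot a-h(\theta)+\psi$ and $|\xi|\le\psi+\eta$. For $f\in\mathscr H(K)$ and $\tau>0$, we can therefore define
\begin{equation}\label{Y}
Y_f(\tau,z):=\frac1{i^d(4\pi\tau)^{d/2}}\int_{\Lambda_0(\theta,\eta)}e^{v^2/4\tau}f(z+v)\,dv,\qquad Y_f(0,z):=f(z).
\end{equation}

\begin{proposition}\label{P-back}
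The integral \eqref{Y} does not depend on the admissible pair, and $y(t)=Y_f(T-t)$ is a tempered solution with $y(T)=f$. If $|f|\le(1+|z|)^m$ in $\E_{\eps/2}$, then $|y|\le C_{\eps,m}(1+|z|)^m$ in $[0,T]\times\E_\eps$.
\end{proposition}

\begin{proof}
The function $\theta\mapsto\theta\cdot a-h(\theta)-|b||\theta|$ is concave and homogeneous on $\R^d$, and positive at $\nabla\delta(a)$. So the admissible pairs form a non-empty path-connected set. The form $e^{v^2/4\tau}f(z+v)\,dv$ is closed. By \eqref{Rev}, it decays exponentially, uniformly along a path of admissible pairs. Stokes' theorem gives the first claim.

A pair admissible at $z$ is admissible near $z$, so $Y_f$ is holomorphic in $z$. The kernel $\tau^{-d/2}e^{v^2/4\tau}$ is annihilated by $\partial_\tau+\Delta_v$. Two integrations by parts, again by Stokes' theorem, give $\partial_\tau Y_f+\Delta Y_f=0$.

The part $|\xi|\le\eta$ of \eqref{Y} is $\int_{|\xi|\le\eta}G(\tau,\xi)f(z+i\xi)\,d\xi$. It tends to $f(z)$ as $\tau\to0$, and the rest tends to $0$ by \eqref{Rev}. The convergence is locally uniform in $\E_0$, so $y$ is smooth up to $t=T$.

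Finally, for $z=a+ib\in\E_\eps$, take $\theta=\nabla\delta(a)$ and $\eta=\eps/2$. Then $z+\Lambda_0\subset\E_{\eps/2}$, and the bound follows from \eqref{Rev}.
\end{proof}

\begin{proposition}\label{P-zero}
If $f\in\mathscr H(K)$ satisfies \eqref{decay}, then $Y_f(T,\cdot)=0$.
\end{proposition}

\begin{proof}
Fix $x\in K^c$, and let $\theta=\nabla\delta(x)$, $\eta=\delta(x)/3$ and $\lambda_0=1/(4T)$. We use orthonormal coordinates $z=(z_1,z')=a+ib$ with $z_1=\theta\cdot z-h(\theta)-\eta$. Then $x_1=2\eta$. The cone $\{|b|<a_1\}$ lies in $\E_\eta$, so $|f|\le C(1+|z|)^m$ on it.

\emph{Step 1: Gaussian decay in the cone.} For $\Re\zeta>|b'|^2$, the point $(\sqrt\zeta,z')$ lies in the cone. The function $\Phi(\zeta,z')=(1+\zeta)^{-m-2}f(\sqrt\zeta,z')$ satisfies $|\Phi|\le C(1+|a'|)^m|1+\zeta|^{-2}$. Hence
$$g(\lambda,z')=\frac1{2\pi i}\int_{\Re\zeta=c}e^{\lambda\zeta}\Phi(\zeta,z')\,d\zeta$$
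does not depend on $c>|b'|^2$. It is entire in $z'$, it vanishes for $\lambda\le0$, and
$$|g(\lambda,z')|\le C(1+|a'|)^me^{\lambda|b'|^2},\qquad\Phi(\zeta,z')=\int_0^\infty e^{-\lambda\zeta}g(\lambda,z')\,d\lambda.$$
Let $z'$ be real and $0<\lambda_1<\lambda_0$. The function $\zeta\mapsto\int_0^{\lambda_1}e^{(\lambda_1-\lambda)\zeta}g\,d\lambda$ is entire of exponential type and bounded for $\Re\zeta\le0$. By \eqref{decay}, it is also bounded for $\zeta>0$. By the Phragm\'en--Lindel\"of principle it is constant, and it tends to $0$ at $-\infty$. So $g=0$ for $\lambda<\lambda_0$, first for real $z'$ and then, by analyticity, for all $z'$.

Now $\Re\zeta-|b'|^2=a_1^2-|b|^2$ when $\zeta=z_1^2$. We use the Laplace integral where this quantity exceeds $1$, and the polynomial bound elsewhere. This yields, for some $n$,
\begin{equation}\label{PL}
|f(z)|\le C(1+|z|)^ne^{-\lambda_0(a_1^2-|b|^2)}\qquad(|b|<a_1).
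\end{equation}

\emph{Step 2: moving the contour.} For $v\in\Lambda_s(\theta,\eta)$, the point $x+v$ has $a_1=2\eta+\psi$ and $|b|=|\xi|\le\eta+\psi$. Since $\Re v^2=\psi^2-|\xi|^2$, \eqref{PL} gives
$$|e^{\lambda_0v^2}f(x+v)|\le C(1+\psi)^ne^{-4\lambda_0\eta\psi}.$$
By Stokes' theorem, the integral of $e^{\lambda_0v^2}f(x+v)\,dv$ over $\Lambda_s$ does not depend on $s$. It tends to $0$ as $s\to\infty$.
\end{proof}

\begin{remark}\rm
We have obtained a theorem of Paley--Wiener type for every compact convex set $K$. The final states of the solutions in Lemma \ref{L-fwd} are exactly the $f\in\mathscr H(K)$ that satisfy \eqref{decay}.

This fails for every non-convex compact set with connected complement. Take $p\notin K$ in the convex hull of $K$. Then $\delta(a)^2\le|a-p|^2+C$, so $f=G(T/2,\cdot-p)$ is bounded in $\E(K^c)$, and it satisfies \eqref{decay}. By backward uniqueness in a half-space \cite{ESS} and analyticity in $x$, a solution ending at $f$ would equal $G(t-T/2,x-p)$ for $t>T/2$. This function is unbounded near $(T/2,p)$.
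\end{remark}

\subsection{The energy estimate}

From now on, $\partial K$ is smooth with positive principal curvatures. Let $p=p(x)$ be the projection of $x$ on $K$, let $S(p)>0$ be the shape operator, and set
$$A(x):=\det(I+\delta S(p))^{-1/2}.$$
Since $\Delta\delta=\operatorname{tr}S(I+\delta S)^{-1}$, we have
\begin{equation}\label{transport}
2\nabla\delta\cdot\nabla A+A\Delta\delta=0.
\end{equation}
In tangent directions, $Dp=(I+\delta S)^{-1}=O((1+\delta)^{-1})$. Differentiating once more, we see that $p$ and $\delta$ have bounded first and second derivatives. Also, $A(1+\delta)^{(d-1)/2}$ is a smooth positive function of $(p,(1+\delta)^{-1})\in\partial K\times[0,1]$. Therefore
\begin{equation}\label{Abound}
A\simeq(1+\delta)^{-(d-1)/2},\qquad|\nabla A|+|\Delta A|\le CA.
\end{equation}
For $\eps>0$ we define
$$N_\eps(f)=\sum_{k=0}^\infty\frac{2^k}{(2k+1)!}\int_{\Omega_\eps}|\nabla^kf|^2(\delta-\eps)^{2k+1}A\,dx,\qquad I_\eps(y)=\int_0^T\!\!\int_{\delta=\eps}|y|^2A\,d\sigma\,dt.$$

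\begin{proposition}\label{P-energy}
There is $C_K$ such that every tempered solution satisfies, for all $\eps>0$,
$$I_\eps(y)\le e^{C_KT}N_\eps(y(T)).$$
If $y(0)=0$, then also $N_\eps(y(T))\le e^{C_KT}I_\eps(y)$.
\end{proposition}

\begin{proof}
To make all integrals converge, we insert an exponential weight, and we compensate for it by moving the boundary. For $\kappa\in(0,1]$, set
$$A_\kappa=Ae^{-\kappa\delta},\qquad\varrho=\delta-\eps-2\kappa(T-t),\qquad w_k=\frac{2^k}{(2k+1)!}\,\varrho^{2k+1}A_\kappa,\qquad w_{-1}=0.$$
Space integrals are taken over $\{\varrho>0\}$. By \eqref{transport}, $A_\kappa\partial_t\varrho+2\nabla\varrho\cdot\nabla A_\kappa+A_\kappa\Delta\varrho=0$. Hence
$$(\partial_t+\Delta)w_k=2w_{k-1}+Vw_k,\qquad V=\Delta A_\kappa/A_\kappa,$$
and $|V|\le C_K$ by \eqref{Abound}. On the other hand,
$$(\partial_t-\Delta)|\nabla^ky|^2=-2|\nabla^{k+1}y|^2.$$
On $\{\varrho=0\}$, all the $w_k$ vanish, and so do their gradients except $\nabla w_0=A_\kappa\nabla\delta$. Green's formula thus gives a telescoping sum:
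\begin{equation}\label{tele}
\frac d{dt}\sum_{k=0}^n\int w_k|\nabla^ky|^2=\int_{\varrho=0}A_\kappa|y|^2\,d\sigma+\sum_{k=0}^n\int Vw_k|\nabla^ky|^2-2\int w_n|\nabla^{n+1}y|^2.
\end{equation}

To let $n\to\infty$, we need Cauchy's inequality in the following form. If $g$ is holomorphic in $B_{\C^d}(0,R)$, then
$$|\nabla^kg(0)|^2\le\binom{k+d-1}k(k!)^2R^{-2k}\sup|g|^2.$$
It holds because the monomials are orthogonal on the unit sphere, where $|z^\alpha|^2$ has mean $(d-1)!\,\alpha!/(d-1+|\alpha|)!$. We apply it with $R=(\delta(x)-\eps/2)/\sqrt2$, as \eqref{cover} allows. Since $4^k(k!)^2\le(2k+1)!$ and $\varrho\le\delta-\eps$, we get
$$w_k\big(|\nabla^ky|^2+|\nabla^{k+1}y|^2\big)\le C(k+1)^{d+1}\Big(1-\frac\eps{2\delta}\Big)^{2k}(1+\delta)^me^{-\kappa\delta},$$
with $C$ and $m$ independent of $k$, $t$ and $x$. The sum over $k$ of the right-hand side is integrable in $\Omega_\eps$. So the series in \eqref{tele} converge uniformly in $t$, and the last term tends to $0$.

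The function $E(t)=\sum_k\int w_k|\nabla^ky|^2$ therefore satisfies $|E'-b|\le C_KE$, where $b(t)=\int_{\varrho=0}A_\kappa|y|^2d\sigma$. Gronwall's lemma gives $\int_0^Tb\le e^{C_KT}E(T)$. If $y(0)=0$, it also gives $E(T)\le e^{C_KT}\int_0^Tb$. As $\kappa\to0$, $E(T)$ increases to $N_\eps(y(T))$ and $\int_0^Tb$ tends to $I_\eps(y)$.
\end{proof}

\begin{corollary}\label{C-gamma}
Let $\gamma>1$. Every tempered solution satisfies
$$\int_0^T\!\!\int_{K^c}|y|^2\delta^{\gamma-2}A\,dx\,dt\le C\|y(T)\|^2_{\A^\gamma}.$$
If $y(0)=0$, the reverse inequality holds too, with another constant.
\end{corollary}

\begin{proof}
Integrate the inequalities of Proposition \ref{P-energy} against $\eps^{\gamma-2}d\eps$ over $(0,\infty)$. Then use \eqref{Abound} and
$$\int_0^\delta\frac{(\delta-\eps)^{2k+1}}{(2k+1)!}\,\eps^{\gamma-2}\,d\eps=\frac{\Gamma(\gamma-1)\,\delta^{2k+\gamma}}{\Gamma(2k+\gamma+1)}.\qedhere$$
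\end{proof}

\subsection{Proofs of Theorem \ref{T-ext} and Corollary \ref{C-box}}

\begin{lemma}\label{L-trace}
Let $\Omega$ have smooth compact boundary, and let $\rho=\dist(\cdot,\partial\Omega)$. Let $y\in C^\infty([0,T]\times\Omega)\cap L^2((0,T)\times\Omega)$ solve the heat equation, with $y(0)\in L^2(\Omega)$. Assume that $\int_0^T\!\int_{\rho=\eps}|y|^2\le M^2$ for all small $\eps$. Then $y(t,p-\eps\nu(p))$ converges weakly in $L^2((0,T)\times\partial\Omega)$ to some $u$ with $\|u\|_{L^2}\le M$. Moreover, $y$ is the solution by transposition with data $y(0)$ and $u$.
\end{lemma}

\begin{proof}
Let $u$ be a weak limit point. Let $\varphi\in C_c^\infty([0,T)\times\overline\Omega)$ vanish on $\partial\Omega$. Near the boundary, $\varphi=\rho\phi$ for some $\phi\in C_c^\infty([0,T)\times\overline\Omega)$. The function $\varphi-\eps\phi$ vanishes on $\{\rho=\eps\}$. We use it in Green's formula in $\{\rho>\eps\}$ and let $\eps\to0$:
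$$\iint y\,(\partial_t+\Delta)\varphi+\int y(0)\varphi(0)=\int_0^T\!\!\int_{\partial\Omega}u\,\partial_\nu\varphi.$$
This is the transposition identity. It determines $u$, so the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-ext}]
Let $y$ solve \eqref{heat} in $K^c$. By interior estimates, $y$ is bounded in each $[0,T]\times\Omega_\eps$. By Lemma \ref{L-fwd}, it is tempered and $y(T)$ satisfies \eqref{decay}. If $u$ is smooth and vanishes near $t=0$, then $I_\eps(y)\to\|u\|_{L^2}^2$ as $\eps\to0$. Proposition \ref{P-energy} and monotone convergence then give $\|y(T)\|_{\A^1}\le C\|u\|_{L^2}$. This extends to all $u$ by density, interior estimates and Fatou's lemma.

If $y(T)=0$, then $I_\eps(y)=0$ for all $\eps$, so $y=0$ and $u=0$. This proves the uniqueness of the control.

Conversely, let $f\in\A^1(K)$ satisfy \eqref{decay}. By Lemma \ref{L-ext} and Propositions \ref{P-back} and \ref{P-zero}, $y(t)=Y_f(T-t)$ is a tempered solution with $y(0)=0$ and $y(T)=f$. Proposition \ref{P-energy} gives $I_\eps(y)\le C\|f\|^2_{\A^1}$ for all $\eps>0$. Together with the decay in Lemma \ref{L-fwd}, this shows that $y\in L^2((0,T)\times K^c)$. Lemma \ref{L-trace} concludes the proof.
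\end{proof}

\begin{proof}[Proof of Corollary \ref{C-box}]
Let $y_v$ be the solution of \eqref{heat} in $K^c$ with control $v$. By \eqref{pot} and interior estimates,
$$|y_v(t,x)|\le Ce^{-c|x|}\|v\|_{L^2((0,t)\times\partial K)}\qquad(x\notin Q).$$
So $\sum_g(\det g)\,y_v(t,gx)$ converges and solves the heat equation in $Q\setminus K$. It vanishes on $\partial Q$ by symmetry. Its Dirichlet datum on $\partial K$ is $v+\mathcal Vv$, where $\|\mathcal Vv(t)\|_{L^2(\partial K)}\le C\|v\|_{L^2((0,t)\times\partial K)}$. This is a Volterra bound, so $I+\mathcal V$ is invertible. Hence every controlled trajectory has this form, and Theorem \ref{T-ext} applies.
\end{proof}

\section{The reachable space in a smooth bounded domain}\label{S-bdd}

We now prove Theorem \ref{T-bdd}. Throughout this section,
$$\gamma=\tfrac{d+1}2,\qquad c_p=p+r\nu(p),\qquad\delta_p(x)=|x-c_p|-r,\qquad\rho=\dist(\cdot,\partial\Omega).$$
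Both sides of \eqref{sum} are ranges of continuous linear maps from a Hilbert space into $L^2_{loc}(\Omega)$. Once they are shown to be equal, the equivalence of norms follows from the closed graph theorem.

\subsection{Preliminaries: an area integral estimate}

Let $V$ be one of the two collars $V_\pm=\{p\pm s\nu(p):p\in\partial\Omega,\ 0<s<r\}$. Hardy's inequality along the normals reads
\begin{equation}\label{Hardy}
\int_V\rho^\alpha|v|^2\le C\int_V\rho^{\alpha+2}\big(|v|^2+|\nabla v|^2\big)\qquad(\alpha>-1,\ v\in C^1(V)).
\end{equation}

\begin{lemma}\label{L-area}
Let $v$ be a smooth solution of the heat equation in $[t_0,t_1]\times V$. For all small $\eps$,
$$\int_{t_0}^{t_1}\!\!\int_{V\cap\{\rho=\eps\}}|v|^2\le\int_V\rho|v(t_1)|^2+C\int_{t_0}^{t_1}\!\!\int_V\rho\big(|v|^2+|\nabla v|^2\big).$$
\end{lemma}

\begin{proof}
Let $w=(\rho-\eps)\chi(\rho)$, where $0\le\chi\le1$ is smooth, equals $1$ near $0$ and vanishes near $r$. In $V\cap\{\rho>\eps\}$, Green's formula gives
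$$\frac d{dt}\int w|v|^2=\int_{\rho=\eps}|v|^2+\int|v|^2\Delta w-2\int w|\nabla v|^2.$$
Integrate in time, and bound the term containing $\Delta w$ by \eqref{Hardy} with $\alpha=0$.
\end{proof}

\subsection{The continuous sums are reachable}

Let $x\in\Omega$ and $p\in\partial\Omega$. The ball $B(p+2r\nu(p),2r)$ does not meet $\Omega$, so $4r\,\nu(p)\cdot(x-p)\le|x-p|^2$. Hence $|x-c_p|^2-r^2\ge|x-p|^2/2$. Since also $\delta_p\ge\rho$, we obtain $\delta_p(x)\ge c(\rho(x)+|x-p|^2)$. It follows that
$$\int_{\partial\Omega}\delta_p(x)^{-\gamma}\,d\sigma(p)\le C\rho(x)^{-\gamma+(d-1)/2}=\frac C{\rho(x)}.$$
By the Cauchy--Schwarz inequality, every measurable family $(g_p)$ satisfies
\begin{equation}\label{CS}
\rho(x)\Big|\int_{\partial\Omega}g_p\,d\sigma(p)\Big|^2\le C\int_{\partial\Omega}\delta_p(x)^\gamma|g_p|^2\,d\sigma(p).
\end{equation}

Let $(f_p)\in L^2(\partial\Omega;\A)$, and let $f$ be the corresponding function in \eqref{sum}. Set
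$$y_p(t,x)=Y_{f_p}(T-t,x-c_p),\qquad y=\int_{\partial\Omega}y_p\,d\sigma(p).$$
By the bounds in Lemma \ref{L-ext} and Proposition \ref{P-back}, $y$ is a smooth solution in $[0,T]\times\Omega$, and $y(T)=f$.

Corollary \ref{C-gamma} bounds $\iint|y_p|^2\delta_p^{\gamma-2}$ over bounded sets by $C\|f_p\|_\A^2$. We combine this with Caccioppoli's inequality on a Whitney covering of $\{\delta_p>0\}$, and with the term $k=0$ of \eqref{norm}:
$$\int_\Omega\delta_p^\gamma|y_p(T)|^2+\int_{T/2}^T\!\int_\Omega\delta_p^\gamma\big(|y_p|^2+|\nabla y_p|^2\big)\le C\|f_p\|^2_\A.$$
Then \eqref{CS} gives
$$\int_\Omega\rho|f|^2+\int_{T/2}^T\!\int_\Omega\rho\big(|y|^2+|\nabla y|^2\big)\le C\int_{\partial\Omega}\|f_p\|^2_\A\,d\sigma(p)<\infty.$$
By \eqref{Hardy}, $y\in L^2((T/2,T)\times\Omega)$. So $y(t_0)\in L^2(\Omega)$ for some $t_0\in(T/2,T)$. By Lemmas \ref{L-area} and \ref{L-trace}, an $L^2$ control steers $y(t_0)$ to $f$. The reachable space does not depend on the initial datum, so $f\in\mathscr R(\Omega)$.

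\subsection{The reachable states are continuous sums}

Set $\beta=2d-2-\gamma$, which is positive. We first show how to produce elements of $\A$.

\begin{lemma}\label{L-Schur}
Let $|\alpha|\le d$, and let $H$ be defined in $(0,T)\times B(0,r)$. The function
$$y(t,x)=\int_0^t\!\!\int_{|\xi|<r}(\partial^\alpha G)(t-t',x-\xi)H(t',\xi)\,d\xi\,dt'\qquad(|x|>r)$$
satisfies $\|y(T)\|_\A^2\le C\iint|H|^2(r-|\xi|)^{-\beta}\,d\xi\,dt$.
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. Then $y$ is tempered by Lemma \ref{L-fwd}. Let $n(\delta)$ be the $L^2$ norm of $y$ on $(0,T)\times\{|x|=r+\delta\}$. Let $m(s)$ be that of $H$ on $(0,T)\times\{|\xi|=r-s\}$.

We have $\int_0^T|\partial^\alpha G(t,x)|\,dt\le C|x|^{2-2d}$. The two spheres are at distance $s+\delta$, so the integral of $|x-\xi|^{2-2d}$ over either of them is at most $C(s+\delta)^{1-d}$. Schur's test gives
$$n(\delta)\le C\int_0^r(s+\delta)^{1-d}m(s)\,ds.$$
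The kernel $k(\delta,s)=\delta^{\gamma/2-1}(s+\delta)^{1-d}s^{\beta/2}$ is homogeneous of degree $-1$. Moreover $\int_0^\infty k(\delta,1)\delta^{-1/2}d\delta<\infty$, because $1<\gamma<2d-1$. So $k$ defines a bounded operator on $L^2(0,\infty)$ \cite[Theorem 319]{HLP}. This means that
$$\int_0^\infty\delta^{\gamma-2}n(\delta)^2\,d\delta\le C\int_0^rs^{-\beta}m(s)^2\,ds.$$
Since $y(0)=0$ and $A\le1$, Corollary \ref{C-gamma} concludes the proof.
\end{proof}

Let $f\in\mathscr R(\Omega)$. It can be reached in time $T/2$. Every solution of \eqref{heat} is a double layer potential with an $L^2$ density \cite{Br1}. So there is $g\in L^2((0,T/2)\times\partial\Omega)$ such that
$$f(x)=\int_0^{T/2}\!\!\int_{\partial\Omega}g(t,p)\,\nu(p)\cdot\nabla G(t,p-x)\,d\sigma(p)\,dt.$$
Let $\mu\in C_c^\infty(\Omega)$ and $\varphi(t)=G(t)*\mu$. Then $\int f\mu=\iint g\,\partial_\nu\varphi$. We apply Lemma \ref{L-area} to $\nabla\varphi$ in the exterior collar $V_+$, with $t_0=0$. We let $\eps\to0$ and average over $t_1\in(T/2,T)$. We then use \eqref{Hardy} $d-2$ times. This gives
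\begin{equation}\label{dual}
\Big|\int f\mu\Big|^2\le C\|g\|_{L^2}^2\sum_{|\alpha|\le d}\int_0^T\!\!\int_{V_+}\rho^{2d-3}|\partial^\alpha\varphi|^2.
\end{equation}

Next we distribute the weight among the balls. Let $x=p_0+s\nu(p_0)$ with $0<s<r$. Since $\nu(p_0)\cdot(c_p-c_{p_0})=O(|p-p_0|^2)$, we have
$$|x-c_p|^2\le(r-s)^2+C|p-p_0|^2.$$
Hence $r-|x-c_p|\ge s/2$ whenever $|p-p_0|\le c\sqrt s$. As $\beta+(d-1)/2=2d-3$, we get
$$\rho(x)^{2d-3}\le C\int_{\partial\Omega}(r-|x-c_p|)_+^\beta\,d\sigma(p)\qquad(x\in V_+).$$
Inserting this in \eqref{dual} yields
$$\Big|\int f\mu\Big|^2\le C\|g\|_{L^2}^2\sum_{|\alpha|\le d}\int_{\partial\Omega}\int_0^T\!\!\int_{|\xi|<r}(r-|\xi|)^\beta|\partial^\alpha\varphi(t,c_p+\xi)|^2\,d\xi\,dt\,d\sigma(p).$$
By the Hahn--Banach and Riesz theorems, there are functions $H_\alpha(p,t,\xi)$, square integrable for the weight $(r-|\xi|)^{-\beta}$, such that for all $\mu$,
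$$\int f\mu=\sum_{|\alpha|\le d}\iiint H_\alpha(p,t,\xi)\,\partial^\alpha\varphi(t,c_p+\xi)\,d\xi\,dt\,d\sigma(p).$$
The support of $\mu$ is at positive distance from the balls, so Fubini's theorem applies. It gives $f(x)=\int_{\partial\Omega}f_p(x-c_p)\,d\sigma(p)$, with
$$f_p(x)=\sum_{|\alpha|\le d}(-1)^{|\alpha|}\int_0^T\!\!\int_{|\xi|<r}(\partial^\alpha G)(t,x-\xi)H_\alpha(p,t,\xi)\,d\xi\,dt.$$
By Lemma \ref{L-Schur}, applied to $H_\alpha(p,T-\cdot,\cdot)$, we have $(f_p)\in L^2(\partial\Omega;\A)$. This completes the proof of Theorem \ref{T-bdd}.\qed

\section{The reachable states with lower order terms}\label{S-lot}

This section proves Theorem \ref{T-lot} and Corollary \ref{C-Stokes}. By interior regularity, all the $x$-derivatives of a solution from rest in $U$ are continuous in $[0,T]\times U$.

\subsection{Preliminaries: three known results}

\begin{enumerate}
\item[(A)] \cite[Theorem 1.1]{ETS}, after translation and scaling. Let $B$ be an open ball. Every function holomorphic near $\overline{\E(B)}$ is the state at time $T$ of a solution from rest in $B$. Conversely, the state at time $T$ of such a solution extends holomorphically to $\E(B)$.

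\item[(B)] \cite{FI}; see \cite[Corollary 4.4]{ETS}, applied in a larger ball. For each ball $D$, there is $M_0=M_0(D,P,T)>0$ with the following property. If $\int_0^T\!\int_De^{M_0/(T-t)}|F|^2<\infty$, there is $v\in C([0,T];L^2(D))\cap L^2(0,T;H^1(D))$ with $Pv=F$ in $D$ and $v(0)=v(T)=0$.

\item[(C)] \cite[Proposition 6.1]{ESS}. Let $\omega(\tau)=\tau e^{(1-\tau)/3}$. There is $c_0$ such that, for all $n>0$ and $v\in C_c^\infty((0,2)\times\R^d)$,
$$\iint\omega^{-2n}e^{-|x|^2/4\tau}\Big(\frac n\tau|v|^2+|\nabla v|^2\Big)\le c_0\iint\omega^{-2n}e^{-|x|^2/4\tau}|\partial_\tau v+\Delta v|^2.$$
\end{enumerate}

Decay estimates like the next one are derived from (C) in \cite{ESS} and \cite[Lemma 2.2]{LS}. We need the rate near the boundary of a large ball, so we give the proof.

\begin{lemma}\label{L-flat}
Let $y$ be a solution from rest in $B(0,R)$ with $y(T)=0$. If $R_0<R$ and $M<(R^2-R_0^2)/4$, then
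$$\int_0^T\!\!\int_{B(0,R_0)}e^{M/(T-t)}\big(|y|^2+|\nabla y|^2\big)<\infty.$$
\end{lemma}

\begin{proof}
Choose $R_1\in(R_0,R)$ with $M<(R_1^2-R_0^2)/4$, and let $w(\tau)=y(T-\tau)$. The statement is invariant under parabolic scaling. So we may assume that $T\ge2$ and
$$|\partial_\tau w+\Delta w|^2\le\frac1{2c_0}\big(|w|^2+|\nabla w|^2\big).$$
By the equation and induction, every $x$-derivative of $w$ is locally $O(\tau^j)$ for all $j$. By approximation, (C) therefore applies to $v=\chi w$, where $\chi\in C_c^\infty([0,2)\times B(0,R))$ equals $1$ in $[0,1]\times B(0,R_1)$.

For $n\ge2$, the lower order terms are absorbed by the left-hand side. The remaining terms are bounded and supported where $|x|\ge R_1$ or $\tau\ge1$. Since $\omega\ge\omega(1)=1$ in $[1,2]$, we obtain
$$\int_0^1\!\!\int_{B(0,R_0)}\omega^{-2n}e^{-|x|^2/4\tau}\big(|w|^2+|\nabla w|^2\big)\le C\sup_{0<\tau\le1}\omega(\tau)^{-2n}e^{-R_1^2/4\tau},$$
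with $C$ independent of $n$.

For a large integer $j$, let $\tau_j=1/j$, and define $n$ by $2n\tau_j(1-\tau_j/3)=R_1^2/4$. The supremum is then attained at $\tau_j$. As $\omega$ is increasing, we get
$$\int_{\tau_{j+1}}^{\tau_j}\int_{B(0,R_0)}\big(|w|^2+|\nabla w|^2\big)\le Ce^{-j(R_1^2-R_0^2)/4}.$$
It remains to multiply by $e^{M(j+1)}$ and to sum over $j$.
\end{proof}

\subsection{Gluing trajectories defined in large balls}

\begin{proposition}\label{P-glue}
Let $K$ be a compact convex set disjoint from the compact set $L$. There is $R=R(K,L,P,T)$, with $L\subset B(0,R)$, for which the following holds. Let $f$ be a function on $B(0,R)\setminus K$ whose restriction to each open ball $B\subset B(0,R)\setminus K$ extends holomorphically to $\E(B)$. Then $f\in\mathscr R_P^+(L)$.
\end{proposition}

\begin{proof}
Choose a bounded open set $U\supset L$ and $\eps>0$ such that $\delta=\dist(\cdot,K)\ge5\eps$ in $\overline U$. Let $D\supset\overline U$ be a ball, and let $M_0$ be given by (B). Set
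$$\ell=M_0/\eps,\qquad c(x)=x+\ell\,\nabla\delta(x)\quad(x\in\overline U).$$
The map $c$ is continuous. By convexity, $\delta(c(x))\ge\ell+5\eps$, so the balls $B(c(x),\ell+5\eps)$ avoid $K$. We take $R$ so large that they all lie in $B(0,R)$.

Choose finitely many points $x_j\in\overline U$ and functions $\chi_j\in C_c^\infty(\R^d)$ such that $\sum\chi_j=1$ near $\overline U$ and
$$|c(x)-c(x_j)|<\eps\qquad(x\in\overline U\cap\supp\chi_j).$$
By (A), there is a solution from rest $y_j$ in $B_j=B(c(x_j),\ell+4\eps)$ with $y_j(T)=f$. The ball $B_j$ contains $\overline U\cap\supp\chi_j$. So $\tilde y=\sum\chi_jy_j$ is defined near $\overline U$, with $\tilde y(0)=0$ and $\tilde y(T)=f$.

Fix $x\in\overline U$. Let $J$ be the set of the $j$ such that $x\in\supp\chi_j$, and let $i\in J$. Near $x$ we have
$$P\tilde y=\sum_{j\in J}[P,\chi_j](y_j-y_i),$$
and the commutators are first order operators. For $j\in J$, the difference $y_j-y_i$ is a solution from rest in $B(c(x),\ell+3\eps)$ that vanishes at time $T$. Moreover $x\in B(c(x),\ell+\eps)$, and
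$$\tfrac14\big((\ell+3\eps)^2-(\ell+\eps)^2\big)>\ell\eps=M_0.$$
By Lemma \ref{L-flat}, $e^{M_0/(T-t)}|P\tilde y|^2$ is integrable over $(0,T)$ times a neighbourhood of $x$. By compactness, it is integrable over $(0,T)\times U$.

Let $v$ be given by (B) for $F=\mathbf 1_UP\tilde y$. Then $\tilde y-v$ is a solution from rest in $U$, and it equals $f$ at time $T$.
\end{proof}

\subsection{Proof of Theorem \ref{T-lot}}

For every ball $B\subset K^c$ we have $\E(B)\subset\E(K^c)$. So, by Proposition \ref{P-glue}, every sum \eqref{finite} belongs to $\mathscr R_P^+(L)$.

Conversely, let $y$ be a solution from rest in $U\supset L$, and let $\chi\in C_c^\infty(U)$ equal $1$ near $L$. The function $P(\chi y)$ is bounded, and it is supported in a compact set disjoint from $L$. We write it as a finite sum $\sum F_j$, where $F_j$ is bounded and supported in a closed ball $K_j$ disjoint from $L$.

Suppose first that $P$ is the heat operator $P_0=\partial_t-\Delta$. Then $\chi y(T)=\sum f_j$, where
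$$f_j(z)=\int_0^T\!\!\int_{K_j}G(T-t,z-p)F_j(t,p)\,dp\,dt.$$
This function is holomorphic in $\E(K_j^c)$, since $\Re(z-p)^2>0$ there for all $p\in K_j$. So $y(T)$ has the form \eqref{finite}.

For a general $P$, take $R\ge\max_jR(K_j,L,P_0,T)$ such that $B(0,R)$ contains $\supp\chi$ and all the $K_j$. Let $y_j$ solve $Py_j=F_j$ in $B(0,R)$, with zero initial and Dirichlet data. By uniqueness, $\chi y=\sum y_j$. Each $y_j$ is a solution from rest in $B(0,R)\setminus K_j$. By the second part of (A), $y_j(T)$ satisfies the assumption of Proposition \ref{P-glue}. We apply that proposition to the operator $P_0$ and find that $y_j(T)\in\mathscr R^+_{P_0}(L)$. The previous case concludes the proof.\qed

\subsection{Proof of Corollary \ref{C-Stokes}}

Let $f$ be divergence free, with components of the form \eqref{finite}. By Theorem \ref{T-lot}, $f=y(T)$ in a neighbourhood $U$ of $L$, where $y$ is a smooth vector field with $P_0y=0$ and $y(0)=0$. Let $\chi\in C_c^\infty(U)$ equal $1$ near $L$, and let $\phi(t)$ be the Newtonian potential of $\chi\dv y(t)$. It vanishes at $t=0$ and at $t=T$. Near $L$, the pair $v=y-\nabla\phi$, $\pi=P_0\phi$ solves the Stokes system, with $v(0)=0$ and $v(T)=f$.

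Conversely, let $(v,\pi)$ be a smooth solution. Then $\pi$ is harmonic in $x$. So $y=v+\int_0^t\nabla\pi$ satisfies $P_0y=0$ and $y(0)=0$. We have $v(T)=y(T)-H$, where $H=\int_0^T\nabla\pi$ is harmonic. Let $\vartheta(t)$ be smooth, vanish near $0$ and equal $1$ near $T$. Then $P_0(\vartheta H)=\vartheta'H$ vanishes near $t=T$, so it can be removed by (B) in a smaller neighbourhood of $L$. Hence the components of $H$, and therefore those of $v(T)$, belong to $\mathscr R^+_{P_0}(L)$. Theorem \ref{T-lot} gives the conclusion.\qed

\end{document}
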